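\documentclass[a4paper,11pt]{amsart}
\usepackage{geometry,amsmath,amssymb,amsthm,hyperref}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\mc}{\mathcal}
\newcommand{\bo}{\boldsymbol}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\dens}{\overline{\operatorname{dens}}}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}
\DeclareMathOperator{\supp}{supp}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\title[Chimeras of coupled logistic maps]{Chimera states and universal dynamics for globally coupled logistic maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
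We consider Kaneko's network of identical logistic maps with uniform all-to-all coupling. We prove that it has stable chimera states for a nonempty open set of parameters, which contains arbitrarily weak couplings. In these states some of the units synchronize into finitely many clusters, while a positive fraction remains desynchronized and chaotic forever. This holds in every sufficiently large finite network, with a number of positive Lyapunov exponents proportional to the size, and also in the thermodynamic limit. The proof rests on a universality theorem: at each of these parameters, every smooth self-map of a cube of any dimension is reproduced, to any precision, by an iterate of the dynamics on stable synchronized states.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The theory of globally coupled maps began with Kaneko's simulations \cite{K89,K90} of the system
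\begin{equation}\label{Eq:Kaneko}
x_i(t+1)=(1-\epsilon)f_a(x_i(t))+\frac{\epsilon}{N}\sum_{j=1}^Nf_a(x_j(t)),\qquad f_a(x)=1-ax^2 .
\end{equation}
There are only two parameters, $a\in(0,2)$ and $\epsilon\in(0,1)$, and the units are interchangeable. Kaneko found that the units can nevertheless split into synchronized clusters, and that changing the sizes of the clusters changes the dynamics as if a parameter had been varied. He also found \emph{partially ordered} states, where a few large clusters coexist with many units that synchronize with no other.

The rigorous theory has developed mostly for expanding or hyperbolic local maps, see \cite{Ke00,BKST,BLS,BL} and the review \cite{T22}. The obstacle in \eqref{Eq:Kaneko} is the critical point. For a single logistic map, parameters with an attracting cycle are dense \cite{GS,Ly}, so chaos is never robust, and in a network the effective parameter moves with the mean field. In this paper we show that the network \eqref{Eq:Kaneko} does sustain robust chaos, side by side with synchronization.

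\subsection{Clusters and the thermodynamic limit}
Divide the units into groups, called clusters, which contain fractions $m_j$ of the population. When $N\to\infty$, each cluster is described by a probability measure, and these measures evolve under a self-consistent transfer operator. Following S\'elley and Tanzi \cite{ST}, we call a cluster synchronized when its measure is a Dirac mass. The division into clusters does not alter \eqref{Eq:Kaneko}, so the masses $m_j$ are part of the initial condition.

We construct a nonempty open set $\mc U$ of parameters $(a,\epsilon)$, accumulating on $\epsilon=0$, where the dependence on the masses is as rich as it can be. For each fixed $(a,\epsilon)\in\mc U$, \emph{every} smooth self-map of a cube is approximated in $C^r$ by an iterate of the dynamics on an attracting set of synchronized states (Theorem \ref{Thm:Universal}).

Wormell \cite{W} showed that a thermodynamic limit can imitate a prescribed map when the local dynamics and the coupling are designed for that map. Here both are fixed. The idea of obtaining all dynamics from rescaled iterates of one map comes from Bonatti and D\'iaz \cite{BD} and Turaev \cite{Tu}. For the distinction between collective and microscopic chaos see \cite{AT}.

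\subsection{Chimera states}
A chimera is a persistent state of a symmetric network in which one part is coherent and another is incoherent \cite{KB,AS}. Chimeras are observed numerically in globally coupled maps, including \eqref{Eq:Kaneko} \cite{K15,CC}. Simulations cannot decide whether they last forever, and in some finite networks they appear to be long transients \cite{WO}.

Bick and Ashwin \cite{BA} studied the existence and persistence of chaotic weak chimeras for populations of phase oscillators with suitably chosen coupling functions. For globally coupled maps, S\'elley and Tanzi \cite{ST} gave a stability criterion for partial synchronization and two examples of chimeras. In the first, both clusters are atomic. In the second, which is sketched, one cluster has a density and the interaction is chosen to vanish on its support. Their evidence for finite networks is numerical. Caby and Guiraud \cite{CG} studied the stability of chimeras in finite globally coupled networks, and ruled out absolutely continuous invariant measures on them in strong coupling regimes. We know of no earlier proof that \eqref{Eq:Kaneko} has a stable chimera with a chaotic incoherent part.

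Our main result, Theorem \ref{Thm:Chimera}, provides one for every $(a,\epsilon)\in\mc U$. For all large $N$ there is an open set of initial conditions, almost all of which behave as follows. All clusters but one synchronize exponentially fast. The remaining cluster contains a fixed positive fraction of the units, each of its units has a positive Lyapunov exponent, and no two of them synchronize. On the attracting synchronization manifold, the number of positive Lyapunov exponents is proportional to $N$. In the thermodynamic limit, the incoherent cluster remains uniformly absolutely continuous in time average.

For this we use universality to make two synchronized clusters follow an expanding circle map, which acts as noise on the incoherent cluster. The analysis of that noise borrows the admissible curves of Viana \cite{V}, and the use of predominantly expanding maps from \cite{LS,BY}.

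\subsection{Organization of the paper}
Sect.~\ref{Sec:Setup} fixes the notation. In Sect.~\ref{Sec:Back} we define $\mc U$ by a condition on a periodic state, and verify this condition at weak coupling. In Sect.~\ref{Sec:Univ} we add light clusters to the periodic state and prove universality. Sect.~\ref{Sec:Chim} treats chimeras.

\section{Setup}\label{Sec:Setup}

\subsection{The self-consistent transfer operator}
We multiply the coordinates in \eqref{Eq:Kaneko} by $a(1-\epsilon)$ and put
\[
c=a(1-\epsilon),\qquad \kappa=\frac{\epsilon}{1-\epsilon}.
\]
Consider finitely many clusters with masses $m_j>0$, $\sum m_j=1$, and \emph{weights} $\omega_j=\kappa m_j$. A state is a tuple $\bo\mu=(\mu_j)$ of compactly supported probability measures on $\R$. It evolves by
\[
(\mc F\bo\mu)_j=F_{\bo\mu*}\mu_j,\qquad F_{\bo\mu}(x)=c-\sum_l\omega_l\int y^2\,d\mu_l(y)-x^2 .
\]
We represent $\mu_j$ as the law of a bounded measurable function $X_j$ on a probability space $\Omega_j$, whose points are the units of the cluster. Writing $\av{\cdot}$ for the mean, the dynamics becomes
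\begin{equation}\label{Eq:Lagr}
X_j\longmapsto c-\sum_l\omega_l\av{X_l^2}-X_j^2 .
\end{equation}
This is a polynomial map of a Banach space, with the supremum norm. If $\Omega_j$ consists of $m_jN$ equally likely points, it is the finite network. Unless stated otherwise, estimates are uniform in the spaces $\Omega_j$, so they cover all $N$ and the thermodynamic limit together.

\subsection{Return maps}
A \emph{chart} is a choice of an affine coordinate $u_j$ on $\R$ for each cluster. A \emph{return map} $\Phi$ is an iterate of \eqref{Eq:Lagr} written in a chart. It has the form $\Phi(u)_j=g_{j,u}\circ u_j$, where the \emph{unit map} $g_{j,u}$ is a composition of real polynomials of degree one or two.

A \emph{test unit} is a point of measure zero added to $\Omega_j$. It counts in the supremum norm but does not affect the other units. By adding a test unit, any $C^r$ estimate on $\Phi$ that is uniform in the $\Omega_j$ gives the same estimate on $g_{j,u}(x)$, jointly in $(u,x)$.

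\subsection{Synchronized states and incoherence}
A cluster \emph{synchronizes} if the diameter of its support tends to zero. On completely synchronized states $(\delta_{x_j})_j$, the operator $\mc F$ reduces to the \emph{cluster map}
\[
G(\bo x)_j=c-\sum_l\omega_lx_l^2-x_j^2 .
\]
The \emph{exponent of a unit} with trajectory $x(t)$ is $\liminf_T\frac1T\sum_{t<T}\log|2x(t)|$. It is the rate at which an infinitesimally close test unit separates from it. The $k$-th \emph{Lyapunov exponent} of a finite-dimensional map at a point is $\liminf_t\frac1t\log\sigma_k(t)$, where $\sigma_k(t)$ is the $k$-th largest singular value of the derivative of the $t$-th iterate. We write $\dens$ for the upper density of a subset of $\N$.

\section{Periodic backgrounds}\label{Sec:Back}

\subsection{A condition on the parameters}
A \emph{field} is a sequence $h\in\ell^\infty(\Z)$. An \emph{orbit} of $h$ is a bounded sequence with $x_{t+1}=h_t-x_t^2$. For $r\le t$ put
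\[
D_x(r,t)=\prod_{i=r+1}^t(-2x_i).
\]

\begin{definition}
A \emph{background} at $(c,\kappa)$ consists of weights $\omega_1,\dots,\omega_p>0$ with sum $\kappa$, and real $Q$-periodic orbits $z^1,\dots,z^p,\alpha$ of the field $h=c-\sum\omega_j(z^j)^2$, such that
\begin{itemize}
\item[B1)] $(z^1,\dots,z^p)$ is a periodic orbit of $G$ with all multipliers inside the unit circle, and $0<|D_{z^j}(0,Q)|<1$ for every $j$;
\item[B2)] $|2\alpha_t|>1$ for all $t$, and $R_{t,r}:=\sum_j\omega_jD_{z^j}(r,t)$ satisfies
\[
\sup_t\sum_{r<t}\left|\frac{R_{t,r}}{D_\alpha(r,t)}\right|<\frac14 .
\]
\end{itemize}
A \emph{loop} is a real orbit $y$ of $h$ which vanishes at exactly one time $\tau$, its \emph{critical time}, equals $\alpha$ for large $t$, and satisfies $y_t-\alpha_t\to0$ as $t\to-\infty$.
\end{definition}

Define $\pi_0=1$, $\pi_{t+1}=-2\alpha_t\pi_t$ for $t\in\Z$, and $M=\pi_Q$, so that $|M|>1$.

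The orbits $z^j$ are attracting and $\alpha$ is repelling. They therefore have unique holomorphic continuations $z^j[h']$, $\alpha[h']$ to complex fields $h'$ near $h$. The derivative of $h'\mapsto-\sum\omega_jz^j[h']^2$ at $h$ is the operator $(Rs)_t=\sum_{r<t}R_{t,r}s_r$. Solving $e=s+Re$ amounts to solving the linearization of $G$ with forcing $s$. By B1), $I-R$ is thus invertible on $\ell^\infty$, and the kernel of its inverse is lower triangular and decays exponentially. Weights $w$ near $\omega$ determine a $Q$-periodic self-consistent field $h(w)$, and
\begin{equation}\label{Eq:Response}
\partial_{w_j}h(\omega)=-(I-R)^{-1}(z^j)^2 .
\end{equation}

Let $y$ be a loop. Start from $\alpha[h']$ at a large time and iterate backwards to time $\tau+1$, using the branches of $\pm\sqrt{h'_t-x}$ that $y$ uses. Call the result $y_{\tau+1}[h']$. The \emph{gap} of $y$ and its derivative at $h$ are
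\begin{equation}\label{Eq:Gap}
\Delta_y(h')=h'_\tau-y_{\tau+1}[h'],\qquad d\Delta_y(s)=\sum_{t\ge\tau}\frac{s_t}{D_y(\tau,t)} .
\end{equation}
If $h'$ is real and $\Delta_y(h')=0$, then $y$ continues to a loop of $h'$, whose past is obtained by iterating $0$ backwards. We put $\Lambda_y=d\Delta_y\circ(I-R)^{-1}$. This functional is given by a summable sequence.

\begin{definition}
A background has \emph{order} $m$ if it has loops $y^1,\dots,y^m$ such that $w\mapsto(\Delta_{y^\ell}(h(w)))_{\ell=1}^m$, restricted to $\sum w_j=\kappa$, is a submersion at $\omega$. We denote by $\mc U$ the set of $(a,\epsilon)\in(0,2)\times(0,1)$ that admit a background of order $2$.
\end{definition}

The set $\mc U$ is open. Indeed, after a small change of $(c,\kappa)$ the two gaps can be closed again by adjusting the weights, and the other conditions are open. Notice also that translating a loop by a multiple of $Q$ does not change $\Delta_y(h(w))$.

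The first lemma says that the reaction of the background cannot cancel a signal which grows along $\alpha$.

\begin{lemma}\label{Lem:Signal}
Let $y$ be a loop. Let $s$ be a sequence which vanishes for large $t$ and such that $s_t/\pi_{t+1}$ has a finite nonzero limit as $t\to-\infty$. Then $\Lambda_y(s_{\cdot-nQ})$ is nonzero for all large $n$, and tends to zero as $|n|\to\infty$.
\end{lemma}

\begin{proof}
The last claim holds because $s_t\to0$ as $|t|\to\infty$. For the first, assume that the limit is $1$. By B2), $R$ has norm less than $1/4$ for the norm $\sup_t|s_t/\pi_{t+1}|$, so $e=\sum_{k\ge0}R^ks$ converges in this norm. The difference $e-(I-R)^{-1}s$ gives a solution of the unforced linearization of $G$ that is bounded in the past, so it vanishes by B1).

Thus $e$ is bounded, and $\tilde e_t=e_t/\pi_{t+1}$ is bounded and summable at $+\infty$. Since $R$ is lower triangular, $\limsup_{t\to-\infty}|\tilde e_t-1|\le1/3$. Now
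\[
M^n\Lambda_y(s_{\cdot-nQ})=\sum_{t\ge\tau}\frac{\pi_{t+1}}{D_y(\tau,t)}\,\tilde e_{t-nQ},
\]
and the fraction is a nonzero constant for large $t$. The modulus of the sum therefore tends to infinity with $n$.
\end{proof}

\subsection{Adding light clusters}
Fix finitely many loops. An \emph{itinerary with spacing $n$} is a sequence $(y^{(\ell)})_{\ell\in\Z}$ of translates of these loops by multiples of $Q$, whose critical times satisfy $t_{\ell+1}-t_\ell\ge n$.

Given a field $h'$ and numbers $\rho=(\rho_\ell)$, define $x=x[h',\rho]$ as follows. Put $x_{t_{\ell+1}}=\rho_{\ell+1}$ and iterate backwards to time $t_\ell+1$. Use the branches of $y^{(\ell+1)}$ in the later half of this time interval, and those of $y^{(\ell)}$ in the earlier half. Then $x$ is an orbit of $h'$ exactly when all the \emph{mismatches} $h'_{t_\ell}-\rho_\ell^2-x_{t_\ell+1}$ vanish.

\begin{lemma}\label{Lem:Add}
There is $\sigma\in(0,1)$ such that the following hold for large $n$, on complex neighbourhoods and with constants that do not depend on the itineraries.
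\begin{itemize}
\item[1)] $x[h',\rho]$ is bounded and holomorphic near $(h,0)$, and
\[
x_t=y^{(\ell)}_t+O(\sigma^n+\|h'-h\|_\infty+\|\rho\|_\infty)\quad\text{for }t_{\ell-1}+\tfrac n3\le t\le t_{\ell+1}-\tfrac n3 .
\]
\item[2)] The $\ell$-th mismatch equals $\Delta_{y^{(\ell)}}(h')-\rho_\ell^2+O(\sigma^n)$.
\item[3)] Given finitely many itineraries, indexed by $i$, the equation
\[
h'=c'-\sum_jw_jz^j[h']^2-\sum_i\nu_ix^i[h',\rho^i]^2
\]
has a unique solution near $h$ when $|c'-c|$, $|w-\omega|$, $\sum|\nu_i|$ and $\max\|\rho^i\|_\infty$ are small. It is holomorphic in these data and real for real data. For $c'=c$ it equals $h(w)+O(\sum|\nu_i|)$.
\end{itemize}
\end{lemma}

\begin{proof}
Outside their critical times the loops stay away from $0$, so the branches are holomorphic on discs of a fixed size. Between two critical times, all but a bounded number of steps take place near $\alpha$, where the branches contract uniformly. This gives 1). It also shows that $x$ is $O(\sigma^n)$-close to $\alpha[h']$ at the time when $y^{(\ell)}$ lands on $\alpha$, which gives 2). By Cauchy's estimate, the last sum in 3) is $O(\sum|\nu_i|)$ in $C^1$. Since $I-R$ is invertible, 3) follows from the implicit function theorem.
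\end{proof}

By uniqueness, the solution in 3) inherits every translation symmetry of the data. If all mismatches vanish, we have an exact orbit of the cluster map with additional clusters of weights $\nu_i$. By holomorphy, the errors above are also small in $C^1$. The lemma holds as well for $p=0$, when $h$ is constant and $R=0$.

\subsection{Weak coupling}

\begin{proposition}\label{Prop:Weak}
Let $a_*\in(0,2)$ be such that the orbit of $0$ under $x\mapsto a_*-x^2$ lands on the positive fixed point $\alpha$. Then $(a_*,0)$ lies in the closure of $\mc U$.
\end{proposition}

One such value is the band-merging parameter $a_*=1.5436\ldots$, and infinitely many others accumulate at $2$.

\begin{proof}
{\bf Step 1} We begin with the uncoupled map. The orbit of $0$ must pass through $-\alpha$, which forces $a_*>1$ and hence $2\alpha>1$. The map $\sqrt{a_*-x}$ is a decreasing self-map of $[0,\sqrt{a_*}]$. It has no $2$-cycle, because the $2$-cycle of $a_*-x^2$ contains a negative point. Its orbits therefore converge to $\alpha$, and we obtain a loop $y$ of the constant field $a_*$ with critical time $0$.

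Define $b\ge1$ by $y_{b+1}=-\alpha$, write $D_t=D_y(0,t)$, and put
\[
J=\sum_{t\ge0}\frac1{D_t},\qquad A=\sum_{t\ge0}\frac{\alpha^2-y_t^2}{D_t}.
\]
We claim that
\begin{equation}\label{Eq:Nondeg}
J\ne0,\qquad A+2\alpha\neq0 .
\end{equation}
The first inequality is the classical transversality property \cite{DH}. We prove both by Gleason's device of reducing modulo $2$.

The sum $Y=\sum y_t^2/D_t$ satisfies $Y=-\frac12\sum y_{t+1}/D_t=-\frac12(a_*J-Y)$. So $Y=-a_*J$, and since $a_*=\alpha^2+\alpha$ we get $A=\alpha(2\alpha+1)J$. Summing the geometric tail gives
\[
J=\sum_{t\le b}\frac1{D_t}+\frac1{(2\alpha+1)D_b}.
\]
The relation $y_{b+3}=y_{b+2}$ shows that $a_*$ is an algebraic integer, hence so are $\alpha$ and the $y_t$. Consequently $Z=(2\alpha+1)D_bJ/2$ is an algebraic integer, congruent to $\alpha+1-y_b$ modulo $2$. Let $\mathfrak p$ be a prime ideal above $2$. From $y_b^2=\alpha^2+2\alpha$ we get $y_b\equiv\alpha$, so $Z\equiv1$ modulo $\mathfrak p$. But $J=0$ would give $Z=0$, and $A=-2\alpha$ would give $Z=-D_b\in\mathfrak p$. This proves \eqref{Eq:Nondeg}.

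{\bf Step 2} We construct a periodic state with three clusters, using Lemma \ref{Lem:Add} with $p=0$. For large $L$, cluster $j\in\{0,1,2\}$ follows the translates of $y$ with critical times $jL+3L\Z$. All weights equal $\nu$, and for now $\rho=0$. The field is $L$-periodic, so all mismatches have a common value $E(c,\nu)$. Likewise, the translates of $y$ with critical times $jL+b$ have a common gap $E'(c,\nu)$.

We have $E'(a_*,0)=0$. Since $y_t-\alpha$ is asymptotic to a nonzero multiple of $(-2\alpha)^t$ as $t\to-\infty$, we also have $E(a_*,0)\sim C_*(-2\alpha)^{-3L}$ with $C_*\ne0$. Observe that $\alpha^2-y_t^2$ equals $-2\alpha$ for $t=b$ and vanishes for $t>b$. By \eqref{Eq:Gap}, the Jacobian matrix of $(E,E')$ at $(a_*,0)$ therefore converges to
\[
\begin{pmatrix}J&A-3\alpha^2J\\ J&-2\alpha-3\alpha^2J\end{pmatrix},
\]
which is invertible by \eqref{Eq:Nondeg}. Both functions are bounded and holomorphic on a fixed ball. Hence $E=E'=0$ has a real solution with
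\[
c-a_*=O((2\alpha)^{-3L}),\qquad \nu\sim-\frac{C_*}{A+2\alpha}(-2\alpha)^{-3L}.
\]
We choose the parity of $L$ so that $\nu>0$, and put $\kappa=3\nu$, $Q=3L$.

{\bf Step 3} We check stability. Let $R$ now be the operator of this periodic state $(x^0,x^1,x^2)$. The product $D_{x^j}(r,t)$ vanishes if $(r,t]$ contains a critical time of cluster $j$, and otherwise is $O((2\alpha)^{t-r})$. Thus the sum in B2) is $O(L\nu)$, which tends to zero.

Let $\bar t\in[0,L)$ be the residue of $t$ modulo $L$. If $R_{t,r}\ne0$, then $(r,t]$ contains at most two multiples of $L$. Hence $t-r\le2L+\bar t-\bar r$, and $|R_{t,r}|\le C(2\alpha)^{\bar t-\bar r-L}$. For the norm $\|s\|_*=\sup_t(2\alpha)^{-\bar t}|s_t|$ this gives
\begin{equation}\label{Eq:Rsmall}
\|R\|_*\le CL(2\alpha)^{-L}.
\end{equation}
Along any solution of the linearized cluster map, the variation $e$ of the field satisfies $e_t=(Re)_t$ once each cluster has passed through $0$. As $R$ is a contraction with finite memory, $e$ decays exponentially, and so does the solution. Thus B1) holds, except that $D_{x^j}(0,Q)=0$.

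{\bf Step 4} We check the order. Let $\Delta_j$ be the gap of the loop with critical time $jL+b$. By \eqref{Eq:Gap}, $|d\Delta_j(s)|\le CL\|s\|_*$. By \eqref{Eq:Response} and \eqref{Eq:Rsmall},
\[
\partial_{w_i}\Delta_j(h(w))=-d\Delta_j\big((x^i)^2\big)+O\big(L^2(2\alpha)^{-L}\big)\longrightarrow-\alpha^2J-2\alpha\delta_{ij}.
\]
So $(\Delta_1,\Delta_2)$ is a submersion on $w_0+w_1+w_2=\kappa$ for large $L$.

Finally, fix $L$ and continue the solution of Step 2 to a very small common value $\rho\ne0$. The open conditions just verified persist, and now $D_{x^j}(0,Q)\ne0$. We have a background of order $2$ at parameters $a=c(1+\kappa)$, $\epsilon=\kappa/(1+\kappa)$ arbitrarily close to $(a_*,0)$.
\end{proof}

\subsection{Backgrounds of arbitrary order}

\begin{proposition}\label{Prop:Order}
Every $(a,\epsilon)\in\mc U$ admits backgrounds of every order $m$.
\end{proposition}

\begin{proof}
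Take a background of order $2$ with loops $y^1,y^2$. Add $T$ clusters, where cluster $j\in\{0,\dots,T-1\}$ follows the translates of $y^1$ by $jQ+TQ\Z$. Give them a common weight $\nu$ and a common $\rho$. The field $h'$ is then $Q$-periodic and all mismatches coincide. We impose on $w$ three equations: the mismatch vanishes, $\Delta_{y^2}(h')=0$, and $\sum w_j=\kappa-T\nu$.

For $\nu=\rho=0$, this system is an $O(\sigma^T)$ perturbation of a submersion. It has a solution $w_T\to\omega$ at which it is still a submersion, and for fixed $T$ this solution continues to small $\rho$ and $\nu$. When $\nu=0$, the linearized cluster map is block triangular, the new multipliers are $O(\rho)$, and the new clusters do not contribute to $R$. So for large $T$, then small $\rho\ne0$, then small $\nu>0$, we obtain a background of period $TQ$. Each translate $y^2_{\cdot-iQ}$ continues to a loop of it. Call its gap $\Delta_i$.

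By continuity, it suffices to find $m$ of these gaps with independent derivatives at $\nu=\rho=0$. The sequence
\[
s_t=\alpha_t^2-(y^1_t)^2=y^1_{t+1}-\alpha_{t+1}
\]
satisfies the hypothesis of Lemma \ref{Lem:Signal}, because $s_t=-(y_t^1+\alpha_t)s_{t-1}$ and $y^1$ approaches $\alpha$ exponentially in the past. Put $A(n)=\Lambda_{y^2}(s_{\cdot-nQ})$ and choose $n_1\ge0$ with $A(n_1)\neq0$. Move weight from the new cluster $j'$ to the new cluster $j$. By \eqref{Eq:Response} and dominated convergence, the derivative of $\Delta_i$ in this direction tends to $A(j-i)-A(j'-i)$ as $T\to\infty$.

Take $j'=n_1$, $i=\ell n_2$ and $j=n_1+\ell'n_2$, with $1\le\ell,\ell'\le m$. As $n_2\to\infty$, the resulting $m\times m$ matrix tends to $A(n_1)I$. We fix $n_2$ large, and then $T$ large.
\end{proof}

\section{Universality of completely synchronized states}\label{Sec:Univ}

\begin{theorem}\label{Thm:Universal}
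Let $(a,\epsilon)\in\mc U$, $d,r\ge1$, $\delta\in(0,1)$, and let $H:[1,2]^d\to(1,2)^d$ be of class $C^r$. There are masses $m_1,\dots,m_K$ with $K>d$, an integer $P$ and a chart with the following properties. In this chart, put $I_j=[1,2]$ for $j\le d$ and $I_j=[-1,1]$ for $j>d$.
\begin{itemize}
\item[1)] $\mc F^P$ maps the set of states with $\supp\mu_j\subset I_j$ for all $j$ into itself, and multiplies the diameter of each support by at most $\delta$.
\item[2)] On $\prod I_j$, the map $G^P$ is $\delta$-close in $C^r$ to $(y,v)\mapsto(H(y),0)$.
\end{itemize}
The same holds for all nearby masses, and hence in every sufficiently large finite network.
\end{theorem}

\begin{remark}
Let $f$ be a diffeomorphism of a closed manifold embedded in $(1,2)^d$, and let $H$ be, near this manifold, the nearest-point projection followed by $f$. Normally contracted invariant manifolds persist under $C^1$ perturbations \cite{BLZ}, so $G^P$ has an attracting manifold on which it is $C^1$-close to $f$. Thus every hyperbolic attractor of a diffeomorphism occurs, up to conjugacy, for an iterate of \eqref{Eq:Kaneko} at one and the same $(a,\epsilon)$.
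\end{remark}

\subsection{Circuits}
Consider bounded functions $u_i$ on probability spaces $\Omega_i$, $i=1,\dots,k$, which we call \emph{registers}. A \emph{circuit} is a finite composition of maps of the following two kinds, with arbitrary real coefficients:
\begin{itemize}
\item \emph{local gates}, $u_i\mapsto\lambda_iu_i+\lambda_i'u_i^2$ for all $i$;
\item \emph{transfers}, $u_i\mapsto u_i+\lambda\av{u_l}$ for one pair $i\ne l$, the other registers being unchanged.
\end{itemize}

\begin{proposition}\label{Prop:Circuit}
Let $(a,\epsilon)\in\mc U$, let $\Gamma$ be a circuit on $k$ registers, and let $r\in\N$ and $\varrho,\delta>0$. There are masses for $k+p$ clusters, for some $p$, and a return map $\Phi$ which is $\delta$-close in $C^r$ to $(u,v)\mapsto(\Gamma(u),0)$ on the ball of radius $\varrho$. On this ball, the unit maps of the last $p$ clusters have derivatives bounded away from zero. These statements are uniform in the probability spaces, and persist under small changes of the masses and of $(a,\epsilon)$.
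\end{proposition}

Each register will be a light cluster that visits the critical point from time to time. Just before a visit its deviations are relatively large, so it is felt in the field. Just after a visit they are very small, so it is sensitive to the field.

\begin{proof}
Let $S$ be three times the number of gates of $\Gamma$. By Proposition \ref{Prop:Order} there is a background of order $kS$. We divide the corresponding loops into $S$ groups of $k$.

{\bf Step 1} Consider one group $y^1,\dots,y^k$, with critical times $\tau_i$. Let $\gamma^i$ solve $\gamma^i_{t+1}=-2y^i_t\gamma^i_t$, with $\gamma^i_t/\pi_t\to1$ as $t\to-\infty$. Then $\gamma^i_{\tau_i}\ne0$, and $\gamma^i_t=0$ for $t>\tau_i$. Let $\beta_i\ne0$ be the value of $D_{y^i}(\tau_i,t)/\pi_{t+1}$ for large $t$. Put
\[
B_i=-\beta_i(\gamma^i_{\tau_i})^2\neq0,\qquad A_{il}=\beta_i\Lambda_{y^i}(\gamma^l_{\cdot+1}).
\]
A \emph{stage} for this group is a map
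\begin{equation}\label{Eq:Stage}
u_i\longmapsto\lambda_iu_i+M^b\Big(B_iu_i^2+\sum_lA_{il}\av{u_l}\Big),\qquad \lambda\in\R^k,\ b\in\Z .
\end{equation}
By Lemma \ref{Lem:Signal}, we can make any one prescribed entry $A_{il}$, $i\ne l$, nonzero by translating $y^l$.

Each gate is a limit, uniformly on complex balls, of compositions of three stages from three given groups. Indeed, letting $b\to-\infty$ in the first and third stages, we obtain arbitrary scalings $u_j\mapsto d_ju_j$ and $u_j\mapsto d_j'u_j$. Take $b=0$ in the second. If all $d_jd_j'\ne0$, the composition is
\[
u_j\longmapsto\tilde\lambda_ju_j+d_j'B_jd_j^2u_j^2+\sum_md_j'A_{jm}d_m\av{u_m},
\]
with $\tilde\lambda$ arbitrary.
\begin{itemize}
\item For a local gate we may assume all $\lambda_j'\ne0$. Take $d_j=s$, $d_j'=\lambda_j'/(B_js^2)$, and let $s\to\infty$.
\item For a transfer from $l$ to $i$ with $\lambda\ne0$, arrange that $A_{il}\ne0$. Take $d_l=s$, $d_i'=\lambda/(A_{il}s)$, all other $d_j=s^2$ and all other $d_j'=1$, and let $s\to0$.
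\end{itemize}
It is therefore enough to approximate a fixed composition of $S$ stages, one for each group, uniformly on complex balls. Cauchy's estimates then give approximation in $C^r$. We denote the data of stage $s$ by $y^{s,i}$, $\lambda_{s,i}$, $b_s$.

{\bf Step 2} Let $n$ be large and even, and $\eta=M^{-n}$. Put $T_1=nQ$, $T_{s+1}=T_s+(2n+b_s)Q$, and $P=T_{S+1}-T_1$. Stage $s$ will occupy the times from $T_s-nQ$ to $T_{s+1}-nQ$.

Add $k$ clusters of weight $\eta^2$. Cluster $i$ follows the loops $y^{s,i}$ translated by $T_s$, repeated with period $P$. At its critical time in a given stage we prescribe the position
\begin{equation}\label{Eq:Rho}
\rho_i=-\frac{\eta^2\lambda_i}{2M^b\beta_i\gamma^i_{\tau_i}},
\end{equation}
computed with the data of that stage.

By Lemma \ref{Lem:Add}, the $kS$ mismatches differ from $\Delta_{y^{s,i}}(h(w))$ by exponentially small terms in $n$. Since the background has order $kS$, they all vanish for some $w$ exponentially close to $\omega$ with $\sum w_j+k\eta^2=\kappa$. We obtain a $P$-periodic orbit $(x^i,\hat z^j)$ of the cluster map at the given $(c,\kappa)$. Here $\hat z^j$ is exponentially close to $z^j$, and during each stage $x^i$ is exponentially close to the corresponding loop.

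At the beginning of each stage we use the coordinates $x^i_t+\eta^3u_i$ for the new clusters, and $\hat z^j_t+\eta^4v_j$ for the old ones. We will show that the evolution over one stage converges as $n\to\infty$: the output $u$ tends to \eqref{Eq:Stage}, and the output $v$ tends to $0$.

{\bf Step 3} Fix a stage and shift time so that $T_s=0$. Then $-nQ\le t\le(n+b)Q$, and $\pi_t$ goes from $\eta$ to $M^b/\eta$. Let $(u,v)$ range over a fixed complex ball. The deviations $\xi^i$, $\zeta^j$ from the periodic orbit, and the deviation $e$ of the field, satisfy
\begin{align*}
\xi^i_{t+1}&=-(2x^i_t+\xi^i_t)\xi^i_t+e_t,&
\zeta^j_{t+1}&=-(2\hat z^j_t+\zeta^j_t)\zeta^j_t+e_t,\\
e_t&=f_t-\sum_jw_j\av{(2\hat z^j_t+\zeta^j_t)\zeta^j_t},&
f_t&:=-\eta^2\sum_i\av{(2x^i_t+\xi^i_t)\xi^i_t}.
\end{align*}
The linearization of \eqref{Eq:Lagr} along the background is exponentially stable. Indeed, it splits into the action on the cluster means and the action on functions of mean zero, and B1) covers both. This stability survives uniformly small changes of the coefficients. Fix $\theta<1$ larger than the rate of decay, and so close to $1$ that $|M|^{-1/(2Q)}\le\theta$.

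We prove by induction on $t$ that, for large $n$,
\begin{equation}\label{Eq:Boot}
\|\zeta_t^j\|\le\eta^3,\qquad
\|\xi^i_t\|\le\begin{cases}n\eta^2|\pi_t|,&t\le\tau_i,\\ \eta^{7/2}|\pi_t|,&t>\tau_i.\end{cases}
\end{equation}
This holds initially. Assume it up to time $t$. Since $|\pi_r|\le C/\eta$, we have $\eta^{3/2}|\pi_r|\le C|\pi_r|^{-1/2}$, and so $|f_r|\le Cn\eta^4\theta^{|r|}$ for $r\le t$. View the equations for $\zeta$ as a linear system with slightly perturbed coefficients and forcing $f$. Its stability gives
\begin{equation}\label{Eq:Field}
\|\zeta^j_{r+1}\|+|e_r|\le Cn\eta^4\big(\theta^{|r|}+\theta^{r+nQ}\big),\qquad r\le t .
\end{equation}

The factors $-(2x^i_r+\xi^i_r)$ are exponentially close to $-2y^i_r$. Over any time interval not containing $\tau_i$, their product is therefore $1+o(1)$ times the corresponding $D_{y^i}$. Also $\sum_r|e_r/\pi_{r+1}|=O(n^2\eta^3)=o(\eta^2)$. Variation of constants now gives, if $t<\tau_i$,
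\begin{equation}\label{Eq:Before}
\xi^i_{t+1}=\eta^2\gamma^i_{t+1}\,(u_i+o(1)),
\end{equation}
and, if $t\ge\tau_i$,
\begin{equation}\label{Eq:After}
\xi^i_{t+1}=(1+o(1))D_{y^i}(\tau_i,t)\Big[-2\rho_i\xi^i_{\tau_i}-(\xi^i_{\tau_i})^2+\sum_{r=\tau_i}^t\frac{(1+o(1))\,e_r}{D_{y^i}(\tau_i,r)}\Big].
\end{equation}
The bracket is $O(n\eta^4)$. Thus \eqref{Eq:Field}--\eqref{Eq:After} imply \eqref{Eq:Boot} at time $t+1$.

{\bf Step 4} By \eqref{Eq:Before}, the factor $n$ can now be removed from the bound on $f$, and hence from \eqref{Eq:Field}. In particular, the output $v$ is $O(\theta^{nQ})$. Moreover, for each fixed $r$,
\[
\eta^{-4}f_r\to\sum_l\gamma^l_{r+1}\av{u_l},\qquad
\eta^{-4}e_r\to\sum_l\big((I-R)^{-1}\gamma^l_{\cdot+1}\big)_r\av{u_l}.
\]
The first limit follows from \eqref{Eq:Boot} and \eqref{Eq:Before}. The second follows by dominated convergence, since the coefficients of the stable linear system converge to those of the background, and its initial condition contributes $O(\theta^{r+nQ})$.

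At the end of the stage, the factor $D_{y^i}(\tau_i,t)$ in \eqref{Eq:After} equals $\beta_iM^b/\eta$. Hence the output $u_i$ converges to
\[
\beta_iM^b\Big[-2\eta^{-2}\rho_i\gamma^i_{\tau_i}u_i-(\gamma^i_{\tau_i})^2u_i^2+\sum_l\Lambda_{y^i}(\gamma^l_{\cdot+1})\av{u_l}\Big],
\]
which is \eqref{Eq:Stage} by \eqref{Eq:Rho}. All estimates are uniform on the ball and in the probability spaces. Composing the $S$ stages proves the approximation.

Now fix $n$. The derivative of the unit map of an old cluster is a product of $P$ factors close to the numbers $-2z^j_t$, which are nonzero by B1). Finally, in the fixed chart $\Phi$ is a polynomial in $c$ and the weights, which gives the persistence.
\end{proof}

\subsection{Computing polynomials}
A \emph{reset} is a local gate that sends one register to $0$ and leaves the others unchanged.

\begin{lemma}\label{Lem:Poly}
Let $y=(\av{u_1},\dots,\av{u_d})$, and let $\Psi$ be a real polynomial with $\Psi(0)=0$. There is a circuit which adds $\Psi(y)$ to a given further register, leaves $u_1,\dots,u_d$ unchanged, and sets its auxiliary registers to $0$. It uses only transfers, resets, and gates $u\mapsto u+\gamma u^2$. Here $\gamma\in(0,1)$ is arbitrary, and on bounded sets of inputs the intermediate values are bounded independently of $\gamma$.
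\end{lemma}

\begin{proof}
A reset followed by transfers loads a register with any linear combination of the means of other registers. To square such a constant $w$, load it into an auxiliary register, apply $u\mapsto u+\gamma u^2$, subtract $w$, and transfer the result with coefficient $1/\gamma$. Products follow from $4ww'=(w+w')^2-(w-w')^2$.
\end{proof}

A $C^r$ function on a cube or an annulus that does not contain the origin is a $C^r$ limit of polynomials vanishing at the origin. To see this, extend the function so that it vanishes at $0$, approximate it by polynomials, and remove their constant terms.

\begin{proof}[Proof of Theorem \ref{Thm:Universal}]
We may assume that $H$ is a polynomial map with $H(0)=0$. By Lemma \ref{Lem:Poly}, a circuit can load $H(y)$ into $d$ auxiliary registers, reset $u_1,\dots,u_d$, transfer $H(y)$ to them, and reset everything else. Its unit maps are constant. Apply Proposition \ref{Prop:Circuit} with $\varrho=3$ and an error smaller than $\delta$ and than the distance from $H([1,2]^d)$ to the boundary of the cube.
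\end{proof}

\section{Chimera states}\label{Sec:Chim}

The chimeras in \cite{ST} are fixed points of $\mc F$. For \eqref{Eq:Kaneko}, a fixed point cannot combine a density with a cluster on an attracting cycle. All units would follow one quadratic map, and an attracting cycle of that map attracts almost every bounded orbit \cite{MS}. In the chimeras below, the synchronized clusters themselves move chaotically.

\begin{theorem}\label{Thm:Chimera}
Let $(a,\epsilon)\in\mc U$. There are masses $m_0,\dots,m_K>0$, an integer $P$, constants $\chi,C>0$, and a nonempty open set of states $\mc V$, defined in \eqref{Eq:V}, such that the following hold for all nearby masses and parameters.
\begin{itemize}
\item[i)] $\mc F^P\mc V\subset\mc V$. From every state in $\mc V$, the clusters $1,\dots,K$ synchronize exponentially fast.
\item[ii)] In a finite network, for Lebesgue almost every initial condition in $\mc V$, every unit of cluster $0$ has exponent at least $\chi$. Any two distinct units $i,j$ of cluster $0$ satisfy
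\[
\dens\{t:|x_i(t)-x_j(t)|<r\}\le C|\log r|^{-1/2},\qquad 0<r<1 .
\]
\item[iii)] Restrict a network of large size $N$ to the manifold on which clusters $1,\dots,K$ are synchronized. At Lebesgue almost every point of this manifold that lies in $\mc V$, at least $\chi N$ Lyapunov exponents are at least $\chi$.
\item[iv)] In the thermodynamic limit, let $\bo\mu\in\mc V$ and let $\mu_0$ have a bounded density. For Lebesgue almost every pair of translations of $\mu_1$ and $\mu_2$ that keeps the state in $\mc V$, the measures $\mu_0(t)$ of cluster $0$ satisfy
\[
\limsup_{T\to\infty}\frac1T\sum_{t<T}\ \sup_{\operatorname{Leb}(A)\le r}\mu_0(t)(A)\le C'|\log r|^{-1/2},\qquad 0<r<1,
\]
where $C'$ depends on the bound for the density.
\end{itemize}
\end{theorem}

Since the masses may vary in an open set, ii) and iii) apply to every sufficiently large $N$. The proof uses constants $q,\beta,d,\delta$, chosen in this order.

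\subsection{The return map}
Let $q$ be a large power of $2$, and $\phi(x)=T_q(x/3)$, where $T_q$ is the Chebyshev polynomial. If $x=3\cos\vartheta$, then $|\phi'(x)|=q|\sin q\vartheta|/(3|\sin\vartheta|)$. On $[-\frac52,\frac52]$ we therefore have $|\phi|\le1$ and $|\phi'|\le\frac23q$, and $\log(q/|\phi'|)$ is bounded in $L^3$ independently of $q$. For uniform $\theta$, the law of $\cos\theta$ has a density in $L^{3/2}$. H\"older's inequality gives
\begin{equation}\label{Eq:Log}
\int_0^{2\pi}\log\frac{q}{|\phi'(u+\cos\theta)|}\,d\theta\le C_0\qquad\text{for }|u|\le\tfrac32,
\end{equation}
with $C_0$ independent of $q$. We fix $q$ with $\log q\ge2C_0+4$.

In the chart that we are about to obtain, write $y=(\av{u_1},\av{u_2})=|y|(\cos\theta,\sin\theta)$. We use the coordinates $\theta$ and
\[
v=(|y|,\,u_0,\,u_1-y_1,\,u_2-y_2,\,u_3,\dots,u_K),
\]
and define $\mc V$ by
\begin{equation}\label{Eq:V}
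\tfrac12<|y|<\tfrac32,\quad\|u_0\|<\tfrac32,\quad\|u_j-y_j\|<1\ \ (j=1,2),\quad\|u_j\|<1\ \ (j\ge3).
\end{equation}

\begin{lemma}\label{Lem:Model}
For every $d\in\N$ and $\delta>0$ there is a return map $\Phi$ which is $\delta$-close in $C^{2q+1}$ on $\mc V$ to
\begin{equation}\label{Eq:Model}
\theta\mapsto d\theta,\qquad v\mapsto(1,\,\phi(u_0+\cos\theta),\,0,\dots,0).
\end{equation}
The estimate includes test units with values in $[-3,3]$. For some $\delta'>0$, the unit maps of clusters $1,\dots,K$ satisfy $\delta'\le|g'|\le\delta$ on $[-3,3]$. All this persists for nearby masses and parameters.
\end{lemma}

\begin{proof}
On the annulus $\frac12\le|y|\le\frac32$, approximate the functions $1$, $\cos\theta$, $\cos d\theta$, $\sin d\theta$ by polynomials vanishing at $0$. The map $\phi$ is the composition of $x/3$ and of copies of $2x^2-1$. So Lemma \ref{Lem:Poly} and local gates on $u_0$ give a circuit arbitrarily close to \eqref{Eq:Model}.

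Choose $\gamma$ in Lemma \ref{Lem:Poly} so small that $|2\gamma u|<1/2$ whenever $u\mapsto u+\gamma u^2$ is applied. Then replace every reset by multiplication by a very small nonzero number. All registers other than $u_0$ now have unit maps whose derivatives are small and bounded away from zero. Apply Proposition \ref{Prop:Circuit} to this circuit with a sufficiently small error.
\end{proof}

For small $\delta$, this proves part i) of Theorem \ref{Thm:Chimera}. From now on, unless stated otherwise, $t$ counts iterates of $\Phi$, and $g_t$ is the unit map of cluster $0$ at step $t$. Fix $L\ge q^2$ such that $|g_t''|\le L$ on $[-2,2]$.

\subsection{Statistics along admissible curves}
A curve $\theta\mapsto(\theta,v(\theta))$ in $\mc V$ is \emph{admissible} if it is defined on an interval of length between $1$ and $2$, and $\|v^{(j)}\|\le\beta$ for $1\le j\le2q$. Here $\beta\le1$ is fixed below.

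Along an admissible curve, the angle of the image is $d\theta+O(\delta)$ in $C^{2q}$. The other coordinates of the image are bounded in $C^{2q}$ by a constant depending only on $q$. As functions of the new angle, they thus have derivatives $O(1/d)$. For $d$ large and $\delta$ small, the image can therefore be cut into admissible curves. The angle is expanded by at least $2$, with distortion $O(\delta)$.

Fix an admissible curve, with normalized Lebesgue measure in $\theta$. Repeated cutting gives increasing partitions $\mc P_t$, whose atoms are mapped by $\Phi^t$ onto admissible curves. The distortions sum geometrically, so on each atom of $\mc P_t$ the angle $\theta_t$ has conditional density at most $2$. The atoms of $\mc P_{t+j}$ have $\theta_t$-length at most $2^{1-j}$.

Fix two units of cluster $0$, possibly equal and possibly test units, with positions $u_t,u_t'$. Write $g[u,u']=\int_0^1g'(u+s(u'-u))\,ds$ for the divided difference, and put
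\[
\xi_t=\log|g_t'(u_t)|,\qquad\psi_t=\log|g_t[u_t,u_t']|,\qquad W_t=2|\xi_t|+|\psi_t|+1+\log2L .
\]
For small $\delta$ we have $\xi_t\le\log q$.

\begin{lemma}\label{Lem:Stat}
Almost surely, $\liminf_T\frac1T\sum_{t<T}\xi_t\ge2$, and every positive sequence $(\ell_t)$ with
\begin{equation}\label{Eq:Rec}
\ell_{t+1}\ge\min\{e^{\xi_t-1}\ell_t,\ e^{-W_t}\}
\end{equation}
satisfies $\dens\{t:\ell_t<r\}\le C|\log r|^{-1/2}$ for $0<r<1$. The constant $C$ depends only on $q$.
\end{lemma}

\begin{proof}
{\bf Step 1} On an atom of $\mc P_t$, regard $g_t[u_t,u'_t]$ as a function of $\theta_t$. It is $O(\beta+\delta)$-close in $C^{2q}$ to one of the functions
\[
\theta\mapsto\phi[u+\cos\theta,\,u'+\cos\theta],\qquad|u|,|u'|\le\tfrac32 .
\]
These form a compact family of trigonometric polynomials of degree exactly $q-1$. At every point, one of their derivatives of order between $0$ and $2q-2$ is therefore bounded away from zero. For small $\beta$ and $\delta$ the same holds for $g_t[u_t,u_t']$, with a fixed order on each of boundedly many intervals.

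We use van der Corput's sublevel estimate \cite{CCW}: if $|f^{(j)}|\ge1$ on an interval and $j\ge1$, then $\operatorname{Leb}\{|f|<s\}\le C_js^{1/j}$. It gives
\begin{equation}\label{Eq:Sub}
\mathbb P(e^{\psi_t}<s\mid\mc P_t)\le Cs^{1/(2q)},
\end{equation}
and the same for $\xi_t$, which is the case of equal units. We draw three consequences.
\begin{itemize}
\item[(a)] Given $\mc P_t$, the second moments of $\xi_t$ and $\psi_t$ are uniformly bounded.
\item[(b)] Given $\mc P_t$, the variables $\xi_t$ and $\psi_t$ are within $C\sigma^j$ in $L^2$ of $\mc P_{t+j}$-measurable functions, for some $\sigma<1$. Indeed, $\max\{\psi_t,\log s\}$ is $C/s$-Lipschitz in $\theta_t$ and lies within $Cs^{1/(4q)}$ of $\psi_t$ in $L^2$. Take $s=2^{-j/2}$.
\item[(c)] $\E(\xi_t\mid\mc P_t)\ge2$. Indeed, \eqref{Eq:Sub} gives uniform integrability. So by \eqref{Eq:Log}, the integral of $\log q-\xi_t$ with respect to $\theta_t$ is at most $C_0+1$ for small $\beta,\delta$. The integrand is nonnegative and the conditional density is at most $2$. This fixes $\beta$.
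\end{itemize}

{\bf Step 2} Let $(Y_t)$ be any sequence with properties (a) and (b), and put $\hat Y_t=Y_t-\E(Y_t\mid\mc P_t)$. Since $\hat Y_{t+j}$ is orthogonal to $\mc P_{t+j}$-measurable functions,
\[
|\E(\hat Y_t\hat Y_{t+j}\mid\mc P_t)|\le C\sigma^j .
\]
A sum of $J$ consecutive $\hat Y_t$ thus has second moment $O(J)$, conditionally on the partition at its first index. It follows that $\frac1T\sum_{t<T}\hat Y_t\to0$ almost surely. For this, apply Chebyshev's inequality and the Borel--Cantelli lemma to the sums up to $n^2$, and to $\sum_{n^2\le t<(n+1)^2}|\hat Y_t|$. Both have $L^2$ norm $O(n)$. Together with (c), this proves the first assertion.

Fix $J\in\N$ and define, with sums over the block $nJ\le t<(n+1)J$,
\[
B_n'=\Big(2J-\sum\xi_t\Big)^+,\qquad B_n''=\sum(W_t-J)^+,\qquad B_n=B_n'+B_n'' .
\]
By (c), $B_n'\le|\sum\hat\xi_t|$. Also $(W_t-J)^+\le W_t^2/J$. Hence $\E(B_n\mid\mc P_{nJ})\le C\sqrt J$. As a Lipschitz function of the $\xi_t,\psi_t$ in its block, $B_n$ satisfies (a) and (b) for the partitions $\mc P_{nJ}$, with constants depending on $J$. So almost surely, for every $J$,
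\begin{equation}\label{Eq:Blocks}
\limsup_T\frac1T\sum_{n<T}B_n\le C\sqrt J .
\end{equation}

{\bf Step 3} Put $V_t=-\log\ell_t$, so that $V_{t+1}\le\max\{V_t+1-\xi_t,\,W_t\}$. The sum of $1-\xi_t$ over block $n$ is at most $B_n'-J$. Since $\xi_t\le\log q$, its sum over any part of the block is at most $B'_n-J+J\log q$. Also $W_t\le J+B_n''$ in the block. Therefore
\[
V_{(n+1)J}\le\max\{V_{nJ}+B_n-J,\ B_n+J\log q\}.
\]
The numbers $a_n=(V_{nJ}-J-J\log q)^+$ then satisfy $a_{n+1}\le(a_n+B_n-J)^+$, and so
\[
J\,\mathbf 1_{\{a_{n+1}>0\}}\le a_n-a_{n+1}+B_n .
\]
Summing and using \eqref{Eq:Blocks}, we get $\dens\{n:a_n>0\}\le C/\sqrt J$. The same bound holds for $\{n:B_n>J\}$. In all other blocks, $V_t\le3J\log q$ throughout. Hence $\dens\{t:V_t>3J\log q\}\le2C/\sqrt J$ for every $J$, which proves the lemma.
\end{proof}

\subsection{Finite networks}
We use the following observation to pass from $\Phi$ to the original time. Orbits starting in $\mc V$ stay in a bounded set, on which the maps $F_{\bo\mu}$ have a Lipschitz constant independent of $N$. Between any time and the next multiple of $P$, distances, derivatives of unit maps and Lebesgue measures of sets therefore grow by at most a fixed factor. So it suffices to prove ii)--iv) at multiples of $P$.

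\begin{proof}[Proof of Theorem \ref{Thm:Chimera}, parts ii) and iii)]
The arcs on which $v$ is constant are admissible. By Fubini's theorem, the conclusions of Lemma \ref{Lem:Stat} hold for all pairs of units at almost every point of $\mc V$. These arcs also foliate the part of the synchronization manifold in $\mc V$, so the same is true there. In the original time, each unit of cluster $0$ thus has exponent at least $2/P$.

For two distinct units put $\ell_t=|u_t-u_t'|$, which is almost surely positive by \eqref{Eq:Sub}. If $\ell_t\le e^{\xi_t}/(2L)$, then $\ell_{t+1}\ge e^{\xi_t}\ell_t/2$. Otherwise $\ell_{t+1}=e^{\psi_t}\ell_t\ge e^{-W_t}$. So \eqref{Eq:Rec} holds, and ii) follows.

Let $N_0=m_0N$. The synchronization manifold has dimension $N_0+K$. On it, the dynamics is a cluster map in which each unit of cluster $0$ is a cluster of its own. Its Jacobian matrix is $(I+\mathbf 1\omega^{\mathsf T})\operatorname{diag}(-2x_j)$, with determinant $(1+\kappa)\prod_j(-2x_j)$. Its norm, for the Euclidean structure induced from $\R^N$, is bounded independently of $N$.

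Over one period, each synchronized cluster contributes a factor of modulus at least $\delta'$ to the determinant. Hence, almost everywhere and for large $N$,
\[
\liminf_t\frac1t\log|\det D\Phi^t|\ge2N_0+K\log\delta'>N_0 .
\]
All singular values of $D\Phi^t$ are at most $e^{C_1t}$, with $C_1$ independent of $N$. For every $k$ and large $t$ we therefore have
\[
N_0t\le kC_1t+(N_0+K)\log^+\sigma_k(t).
\]
If $k\le N_0/(2C_1)$ and $N_0\ge K$, this gives $\log\sigma_k(t)\ge t/4$, which proves iii).
\end{proof}

\subsection{The thermodynamic limit}

\begin{proof}[Proof of Theorem \ref{Thm:Chimera}, part iv)]
For a test unit of cluster $0$ starting at $u\in(-\frac32,\frac32)$, define
\[
\ell_0(u)=\tfrac12,\qquad\ell_{t+1}(u)=e^{\xi_t-1}\min\{\ell_t(u),\ e^{\xi_t}/(2L)\}.
\]
This sequence satisfies \eqref{Eq:Rec}, and $\ell_t\le\frac12$ because $L\ge q^2$. Put $g^t=g_{t-1}\circ\dots\circ g_0$. Within distance $e^{\xi_t}/(2L)$ of $u_t$ we have $|g_t'|\ge e^{\xi_t}/2$. By induction, $g^t$ maps an interval around $u$, contained in $[-2,2]$, diffeomorphically onto the interval of radius $\ell_t(u)$ around $u_t$.

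Let $E=\{u:\ell_t(u)\ge s\}$. The map $g^t$ has negative Schwarzian derivative. By the Koebe principle \cite{MS}, a diffeomorphic branch of it has distortion bounded by an absolute constant on the preimage of the middle half of its image. Each $u\in E$ therefore lies in an open interval $I\subset[-2,2]$ that is mapped with bounded distortion onto an interval of length $s$. For every Borel set $A$,
\[
\operatorname{Leb}(I\cap(g^t)^{-1}A)\le C\operatorname{Leb}(I)\operatorname{Leb}(A)/s .
\]
Any compact subset of $E$ has a finite cover by such intervals with multiplicity at most two. Thus $\operatorname{Leb}(E\cap(g^t)^{-1}A)\le C\operatorname{Leb}(A)/s$. Taking $s=\sqrt r$, we obtain
\begin{equation}\label{Eq:AC}
\sup_{\operatorname{Leb}(A)\le r}(g^t_*\mu_0)(A)\le\mu_0\{u:\ell_t(u)<\sqrt r\}+C\Big\|\frac{d\mu_0}{du}\Big\|_\infty\sqrt r .
\end{equation}

Translating $\mu_1$ and $\mu_2$ changes only $y$, and the circles on which $|y|$ is constant are unions of admissible curves. By Fubini's theorem, for almost every translation Lemma \ref{Lem:Stat} applies to $\mu_0$-almost every test unit. Fatou's lemma then bounds the upper time average of the first term on the right of \eqref{Eq:AC} by $C|\log r|^{-1/2}$. This proves iv).
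\end{proof}

\begin{remark}
The construction gives no useful lower bound on the size of $\mc U$, on the size of $\mc V$, or on the incoherent mass $m_0$. We do not claim that these chimeras are the ones reached from uniformly random initial data in simulations.
\end{remark}

\end{document}
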